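\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\hb}{\widehat\beta}
\newcommand{\GL}{\mathrm{GLem}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title[The sharp geometric lemma in Heisenberg groups]{The sharp geometric lemma for low-dimensional uniformly rectifiable sets in Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $1\le k\le n$. Chen, F\"assler and Zambanini proved that $k$-dimensional intrinsic Lipschitz graphs in $\HH^n$ satisfy a geometric lemma for horizontal $\beta$-numbers. Their exponent is $4$ for $k\in\{1,n\}$ and at least $32$ otherwise. We obtain the exponent $4$ for every $k$ and for every uniformly rectifiable set. More precisely, the $L^q$-based geometric lemma with exponent $p$ holds for all such sets if and only if $p\ge4$ and $1/p<1/q+1/k$. We deduce that uniform rectifiability is equivalent to the geometric lemma with exponent $4$ for stratified $\beta$-numbers. For $k=n$ we show that the ordinary horizontal $\beta$-numbers suffice. The same idea proves the traveling salesman theorem in $\HH^1$ at the endpoint exponent $4$, answering a question of Li and Schul.
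\end{abstract}

\maketitle

\section{Introduction}

\subsection{Definitions}
We write points of $\HH^n=\R^{2n}\times\R$ as $x=(\bar x,t)$, with $\bar x=(\xi,\eta)\in\R^n\times\R^n$. A bar always denotes projection to $\R^{2n}$. The group law is
\[
x\cdot x'=\bigl(\bar x+\bar x',\,t+t'+\tfrac12\omega(\bar x,\bar x')\bigr),\qquad
\omega(\bar x,\bar x')=\xi\cdot\eta'-\eta\cdot\xi'=\langle J\bar x,\bar x'\rangle .
\]
The metric is $d(x,x')=\|x^{-1}x'\|$, where $\|x\|=(|\bar x|^4+16t^2)^{1/4}$. Balls are closed, and $B_E(x,r)=E\cap B(x,r)$.

Let $1\le k\le n$. A subspace $W\subset\R^{2n}$ is \emph{isotropic} if $\omega$ vanishes on $W\times W$. The family $\cV_k$ of \emph{horizontal $k$-planes} consists of the sets $x\cdot(W\times\{0\})$ with $W$ isotropic of dimension $k$. For $V\in\cV_k$ put
\[
\rho_V(y)=d(y,V),\qquad \bar\rho_V(y)=\dist(\bar y,\bar V).
\]
Both functions are $1$-Lipschitz on $\HH^n$, and $\bar\rho_V\le\rho_V$.

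A closed set $E$ is \emph{$k$-regular} if $\mu=\cH^k|_E$ satisfies $\mu(B(x,r))\sim r^k$ for $x\in E$ and $0<r\le\diam E$. Let $B$ be a ball of radius $r$, either in $E$ with the measure $\mu$ or in $\R^k$ with Lebesgue measure. We write
\[
[\rho]_{q,B}=\Bigl(\fint_B(|\rho|/r)^q\Bigr)^{1/q}\quad(0<q<\infty),\qquad [\rho]_{\infty,B}=\sup_B|\rho|/r .
\]
With $B=B_E(x,r)$, the \emph{horizontal} and \emph{stratified} $\beta$-numbers are
\[
\beta_q(x,r)=\inf_{V\in\cV_k}[\rho_V]_{q,B},\qquad
\hb_q(x,r)^4=\inf_{V\in\cV_k}\bigl([\bar\rho_V]_{q,B}^2+[\rho_V]_{q,B}^4\bigr).
\]
These are the numbers $\beta_{q,\cV_k}$ and $\hb_{q,\cV_k}$ of \cite{CFZ}. The set $E$ satisfies the \emph{geometric lemma} $\GL(h,p)$ if
\[
\int_0^R\int_{B_E(x_0,R)}h(x,r)^p\,d\mu(x)\frac{dr}r\le CR^k\qquad(x_0\in E,\ 0<R\le\diam E).
\]

A $k$-regular set $E$ is \emph{uniformly rectifiable} if it has big pieces of Lipschitz images. This means that there are $L,\theta>0$ such that, for all $x\in E$ and $0<r<\diam E$, some $L$-Lipschitz map $F:A\to\HH^n$ with $A\subset B(0,r)\subset\R^k$ satisfies $\mu(B(x,r)\cap F(A))\ge\theta r^k$.

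A $k$-dimensional \emph{intrinsic Lipschitz graph} is the image of a Lipschitz map $\Phi:W\to\HH^n$ of the form $\Phi(w)=(w,0)\cdot\varphi(w)$. Here $W$ is isotropic of dimension $k$, and $\varphi$ takes values in $W^\perp\times\R$. By the triangle inequality, this is equivalent to the usual condition $\|(w-w',0)\Phi(w)^{-1}\Phi(w')\|\le L|w-w'|$. The map $\Phi$ is bi-Lipschitz, so these graphs are uniformly rectifiable.

\subsection{Known results}
In Euclidean space, Dorronsoro's theorem \cite{Do} gives the geometric lemma with exponent $2$ for Lipschitz graphs. David and Semmes \cite{DS1,DS2} showed that this condition characterizes uniform rectifiability. In $\HH^n$ the best previous results are as follows.

\emph{Geometric lemmas.} Chen, F\"assler and Zambanini \cite[Theorem 1.2]{CFZ} proved $\GL(\beta_2,p(k))$ for intrinsic Lipschitz graphs. For $1<k<n$ their proof gives $p(2)=32$ and $p(k)=4(k+1)p(k-1)$. They also proved $\GL(\hb_2,4)$ for $k=n$ and $\GL(\hb_\infty,4)$ for $k=1$. The case $k=1$ goes back to \cite{LS1,Li}, and there the sharpness of the exponent $4$ comes from a curve of Juillet \cite{Ju}.

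\emph{Converses.} Improving on Hahlomaa \cite{Ha}, F\"assler, Pinamonti and Zambanini \cite{FPZ} showed that $\GL(\hb_1,4)$ implies a corona decomposition by intrinsic Lipschitz graphs, and that such a decomposition implies uniform rectifiability. In \cite{CFZ} the corona decomposition is characterized by a geometric lemma for the projection to $\R^{2n}$ together with a weak geometric lemma. These papers do not derive any of these conditions from uniform rectifiability when $k>1$.

\emph{Traveling salesman.} In $\HH^1$, Li and Schul proved that summability of $\beta_\infty^4$ is necessary for a set to lie on a rectifiable curve \cite{LS1}. Improving on \cite{FFP}, they proved that summability of $\beta_\infty^p$ for some $p<4$ is sufficient \cite{LS2}. They asked whether $p=4$ is sufficient. The question is recorded as open in \cite{Li,FV}. Li \cite{Li} obtained a characterization in terms of the larger numbers $\hb_\infty$.

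\subsection{New results}

\begin{mainthm}\label{A}
Let $1\le k\le n$, $1\le p<\infty$ and $1\le q\le\infty$.
\begin{enumerate}
\item[(a)] If $p\ge4$ and $\frac1p<\frac1q+\frac1k$, every uniformly rectifiable $k$-regular set in $\HH^n$ satisfies $\GL(\beta_q,p)$.
\item[(b)] If $p\ge4$ and $\frac2p<\frac1q+\frac1k$, every such set satisfies $\GL(\hb_q,p)$.
\item[(c)] Both ranges are exact. For any other $(p,q)$, the respective conclusion fails for some $k$-dimensional intrinsic Lipschitz graph in $\HH^n$.
\end{enumerate}
The constants in \textup{(a)} and \textup{(b)} depend only on $n,k,p,q$ and on the regularity and big pieces constants.
\end{mainthm}

In particular, $\GL(\beta_2,4)$ and $\GL(\hb_2,4)$ hold for all $k\le n$, and $\GL(\beta_\infty,4)$ holds exactly when $k\le3$.

Recall from \cite{FPZ} what it means for $E$ to have a \emph{corona decomposition by intrinsic Lipschitz graphs}. For each $\eps>0$, the dyadic cubes of $E$ split into a Carleson family of bad cubes and a family of stopping-time trees whose top cubes form a Carleson family. Each tree has a graph $\Gamma$ with intrinsic Lipschitz constant at most $\eps$ such that $d(x,\Gamma)\le\eps\diam Q$ whenever $Q$ is in the tree, $x\in E$ and $d(x,Q)\le\diam Q$.

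\begin{mainthm}\label{B}
For a $k$-regular set $E\subset\HH^n$, $1\le k\le n$, the following are equivalent.
\begin{enumerate}
\item[(i)] $E$ is uniformly rectifiable.
\item[(ii)] $E$ satisfies $\GL(\hb_q,4)$ for one, or every, $q\in[1,\infty]$ with $\frac1q>\frac12-\frac1k$.
\item[(iii)] $E$ has a corona decomposition by intrinsic Lipschitz graphs.
\end{enumerate}
If $k=n$, they are also equivalent to:
\begin{enumerate}
\item[(iv)] $E$ satisfies $\GL(\beta_q,4)$ for one, or every, $q\in[1,\infty]$ with $\frac1q>\frac14-\frac1n$.
\end{enumerate}
\end{mainthm}

The implications (ii)$\Rightarrow$(iii)$\Rightarrow$(i) are from \cite{FPZ}. Our contribution is (i)$\Rightarrow$(ii) and the equivalence with (iv).

The numbers $\beta_\infty(x,r)$ and $\hb_\infty(x,r)$ make sense for any set $E$ and any center $x$. We let them be $0$ if $B_E(x,r)$ is empty. Below $k=1$, and $dx$ is Lebesgue measure on $\HH^1$.

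\begin{mainthm}\label{C}
Let $E\subset\HH^1$ be any set such that
\[
\mathcal T(E):=\diam E+\int_0^\infty\int_{\HH^1}\beta_\infty(x,r)^4\,dx\,\frac{dr}{r^4}<\infty .
\]
Then $E$ lies on a rectifiable curve of length at most $C\mathcal T(E)$, where $C$ is an absolute constant.
\end{mainthm}

Together with \cite{LS1}, this shows that the length of the shortest curve containing $E$ is comparable to $\mathcal T(E)$.

\subsection{The two main ideas}
The projection of a Lipschitz map $\R^k\to\HH^n$ has an isotropic derivative, but averages of this derivative need not be isotropic. We use the Jacobian structure of $\omega$ to show that the defect is \emph{quadratic} in an $H^{1/2}$ norm of the affine approximation error. This allows us to correct the average with no loss in the exponent, even where it is degenerate. The vertical error is then handled by the Poincar\'e inequality, as in the case $k=n$ of \cite{CFZ}.

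For Theorems \ref{B}(iv) and \ref{C} we use a rigidity property of planes of maximal dimension. If two horizontal $n$-planes in $\HH^n$ are $\eps$-close on a sufficiently rich set, then their projections are $O(\eps^2)$-close. We sum this estimate over scales.

\section{Preliminaries}

We write $a\lesssim b$ if $a\le Cb$, where $C$ depends only on the dimensions, the exponents, and the regularity and big pieces constants. For a regular set, $\mu(B(x,r))\lesssim r^k$ for all balls. The lower bound extends to radii up to any fixed multiple of $\diam E$. For $x\in E$ we have $\beta_q\le1$ and $\hb_q^4\le2$, so geometric lemmas also extend to such radii. Both numbers increase with $q$. The infima over planes are attained, because the horizontal planes meeting a compact set form a compact family.

A horizontal plane $V$ is an affine subspace of $\R^{2n+1}$, and $x\mapsto\bar x$ is an isometry of $(V,d)$ onto $\bar V$. Left translations and the maps $(\bar x,t)\mapsto(O\bar x,t)$, with $O$ unitary, are affine isometries that induce isometries of $\R^{2n}$. Together they act transitively on $\cV_k$.

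Put $U(x)=\frac12\xi\cdot\eta-t$. By direct computation, the last coordinate of $x^{-1}x'$ equals
\begin{equation}\label{vert}
\tfrac12(\xi'-\xi)\cdot(\eta+\eta')-\bigl(U(x')-U(x)\bigr).
\end{equation}
Both this coordinate and $\frac12(\xi'-\xi)\cdot(\eta'-\eta)$ are at most $\frac14d(x,x')^2$ in absolute value. Hence
\begin{equation}\label{taylor}
|U(x')-U(x)-\eta\cdot(\xi'-\xi)|\le\tfrac12d(x,x')^2 .
\end{equation}

For $0<q\le\infty$ let
\[
\kappa(q)=(1/q+1/k)^{-1}.
\]
The strict inequalities in Theorem \ref{A}(a) and (b) read $p>\kappa(q)$ and $p>2\kappa(q)$. We call $(q_1,q_2)\in[1,\infty]^2$ \emph{admissible} if $\kappa(q_1)<2$ and $\kappa(q_2)<4$.

\begin{lemma}\label{interp}
Let $E$ be $k$-regular and $B=B_E(x,r)$, with $x\in E$ and $r\lesssim\diam E$. Let $0<q_0\le q\le\infty$. If $\rho\ge0$ is $1$-Lipschitz and $[\rho]_{q_0,2B}\le2$, then
\[
[\rho]_{q,B}^{\kappa(q)}\lesssim[\rho]_{q_0,2B}^{\kappa(q_0)} .
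\]
\end{lemma}

\begin{proof}
We may assume $q_0<\infty$. Put $m=[\rho]_{\infty,B}$ and $I=[\rho]_{q_0,2B}^{q_0}$. Since $\inf_{2B}\rho\le4r$, we have $m\le7$. The ball in $E$ of radius $mr/14$ about a maximum point of $\rho|_B$ lies in $2B$, and $\rho\ge mr/2$ on it. Thus $m^{q_0+k}\lesssim I$, and
\[
[\rho]_{q,B}\lesssim m^{1-q_0/q}I^{1/q}\lesssim I^{(1+k/q)/(q_0+k)} .
\]
Now use $(1+k/q)\kappa(q)=k$ and $\kappa(q_0)=q_0k/(q_0+k)$.
\end{proof}

Besides standard analysis, we use the following results.
\begin{enumerate}
\item[(R1)] (Schul \cite[Corollary 1.2]{Sc}.) A $k$-regular metric space with big pieces of Lipschitz images of subsets of $\R^k$ has big pieces of bi-Lipschitz images, quantitatively.
\item[(R2)] (Wenger--Young \cite{WY}.) For $k\le n$, every $L$-Lipschitz map from a subset of $\R^k$ to $\HH^n$ has a $C_nL$-Lipschitz extension to $\R^k$.
\item[(R3)] (\cite[Corollaries 1.7 and 1.8]{FPZ}.) Let $E$ be $k$-regular. Let $\beta_{\rm pr}(x,r)$ be the infimum of $[\,y\mapsto\dist(\bar y,W)\,]_{1,B_E(x,r)}$ over all affine $k$-planes $W\subset\R^{2n}$. Suppose that $E$ satisfies $\GL(\beta_{\rm pr},2)$, and also $\GL(\mathbf 1_{\{\beta_\infty>\eps\}},1)$ for every $\eps>0$. Then $E$ has a corona decomposition by intrinsic Lipschitz graphs. Every $k$-regular set with such a decomposition is uniformly rectifiable.
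\item[(R4)] (Li \cite[Theorem 1.5]{Li}.) For $E\subset\HH^1$, define $\widehat{\mathcal T}(E)$ like $\mathcal T(E)$, with $\hb_\infty$ in place of $\beta_\infty$. If it is finite, then $E$ lies on a rectifiable curve $\Gamma$ with $\cH^1(\Gamma)\le C\widehat{\mathcal T}(E)$.
\item[(R5)] (Remez inequality, Brudnyi--Ganzburg \cite{BG}.) If $\Delta\subset\R^n$ is a ball, $Z\subset\Delta$ has positive measure and $P$ is a polynomial of degree at most $2$, then $\sup_\Delta|P|\le(4n|\Delta|/|Z|)^2\sup_Z|P|$.
\end{enumerate}

\section{A Dorronsoro theorem for maps into $\HH^n$}

A \emph{horizontal affine map} is a map $H(v)=x\cdot(Sv,0)$, where $x\in\HH^n$ and $S:\R^k\to\R^{2n}$ is linear with isotropic image. We do not require $S$ to be injective. For $k\le n$, the image of $H$ lies in a plane of $\cV_k$.

\begin{theorem}\label{maps}
Let $k,n\ge1$, let $(q_1,q_2)$ be admissible, and let $F:\R^k\to\HH^n$ be $L$-Lipschitz. Put
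\[
\Theta_F(w,r)=\inf_H\Bigl([\bar F-\bar H]_{q_1,B(w,r)}^2+[d(F,H)]_{q_2,B(w,r)}^4\Bigr),
\]
where $H$ ranges over horizontal affine maps. Then, for all $w_0\in\R^k$ and $R>0$,
\[
\int_0^R\int_{B(w_0,R)}\Theta_F(w,r)\,dw\,\frac{dr}r\lesssim(L^2+L^4)R^k .
\]
\end{theorem}

We need two lemmas. The first requires no linear independence.

\begin{lemma}\label{linalg}
Let $Z\subset\R^{2n}$ be a $J$-invariant subspace. Let $v_1,\dots,v_k\in Z$ satisfy $|\omega(v_i,v_j)|\le\tau$ for all $i,j$. Then there is an isotropic subspace $W\subset Z$ with $\dist(v_j,W)^2\le C_k\tau$ for all $j$.
\end{lemma}

\begin{proof}
We use induction on $k$. The case $k=1$ is trivial. We may assume that $v_1\ne0$ is the longest of the vectors. Put $e=v_1/|v_1|$ and write
\[
v_j=a_je+b_jJe+v_j',\qquad v_j'\in Z':=Z\cap\{e,Je\}^\perp .
\]
Then $|v_1||b_j|=|\omega(v_1,v_j)|\le\tau$ and $|a_i|,|b_i|\le|v_1|$. Hence $b_j^2\le\tau$ and $|a_ib_j|\le\tau$. Since $\omega(v_i,v_j)=a_ib_j-a_jb_i+\omega(v_i',v_j')$, we get $|\omega(v_i',v_j')|\le3\tau$. Apply the induction hypothesis to $v_2',\dots,v_k'$ to obtain $W'\subset Z'$. Then $W=\R e\oplus W'$ is isotropic, and $\dist(v_j,W)^2\le\tau+3C_{k-1}\tau$.
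\end{proof}

The second is a known estimate for Jacobians; see \cite{BN} for much more general results.

\begin{lemma}\label{jac}
Let $\phi\in C_c^\infty(\R^k)$, and let $u_1,u_2:\R^k\to\R$ be Lipschitz with compact support. Then
\[
\Bigl|\int\phi\,(\partial_iu_1\partial_ju_2-\partial_ju_1\partial_iu_2)\Bigr|\le C_\phi\|u_1\|_{H^{1/2}}\|u_2\|_{H^{1/2}} .
\]
\end{lemma}

\begin{proof}
We have $|\zeta_i\zeta_j'-\zeta_j\zeta_i'|\le|\zeta+\zeta'|\min(|\zeta|,|\zeta'|)$. By Plancherel's theorem, the left side is therefore at most a constant times
\[
\iint|\zeta+\zeta'|\,|\hat\phi(-\zeta-\zeta')|\;|\zeta|^{1/2}|\hat u_1(\zeta)|\;|\zeta'|^{1/2}|\hat u_2(\zeta')|\,d\zeta\,d\zeta' .
\]
Since $|\zeta|\hat\phi(\zeta)\in L^1$, Young's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maps}]
After composing $F$ with a dilation $(\bar x,t)\mapsto(\lambda\bar x,\lambda^2t)$, we may assume $L=1$. Write $F=(f,f_*)$ with $f=\bar F$. Then $f$ is $1$-Lipschitz and
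\[
|f_*(v')-f_*(v)-\tfrac12\omega(f(v),f(v')-f(v))|\le\tfrac14|v'-v|^2 .
\]
So $f_*$ is locally Lipschitz, and
\begin{equation}\label{contact}
\partial_if_*=\tfrac12\omega(f,\partial_if)\quad\text{a.e.}
\end{equation}
The identity $\partial_i\,\omega(f,\partial_jf)-\partial_j\,\omega(f,\partial_if)=2\omega(\partial_if,\partial_jf)$ holds for smooth maps. By mollification it holds for Lipschitz maps in the sense of distributions. Thus \eqref{contact} gives
\begin{equation}\label{iso}
\omega(\partial_if,\partial_jf)=0\quad\text{a.e.}
\end{equation}

We may assume $q_2\ge2$. Put $b=q_2/2$, so that $1/b>1/2-2/k$. Choose $\sigma\in[1,\infty)$ and then $s\in[\frac12,1)$ such that
\begin{equation}\label{exps}
\frac12-\frac1k<\frac1\sigma<\frac1b+\frac1k,\qquad \frac12-\frac sk<\min\Bigl(\frac1\sigma,\frac1{q_1}\Bigr).
\end{equation}
Let $B_1$ be the unit ball of $\R^k$. Fix an even function $0\le\phi\in C_c^\infty(B_1)$ with integral $1$. Fix $\chi\in C_c^\infty(2B_1)$ with $\chi=1$ on $B_1$. Given $(w,r)$, define
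\begin{gather*}
m=\int\phi(v)f(w+rv)\,dv,\qquad M=\int\phi(v)Df(w+rv)\,dv,\\
g(v)=\frac{f(w+rv)-m}r-Mv,\qquad \alpha(w,r)=\|\chi g\|_{H^s(\R^k)} .
\end{gather*}

\emph{Step 1: a Carleson estimate for $\alpha$.} We claim that
\begin{equation}\label{alpha}
\int_0^R\int_{B(w_0,R)}\alpha(w,r)^2\,dw\,\frac{dr}r\lesssim R^k .
\end{equation}
The argument is a variant of the Fourier proof of Dorronsoro's theorem, found for example in \cite{Az}. The left side depends only on the restriction of $f-f(w_0)$ to $B(w_0,3R)$. After a cutoff, we may therefore assume in this step that $f$ is Lipschitz, has compact support, and satisfies $\|Df\|_2^2\lesssim R^k$.

The $H^s$-valued function $w\mapsto\chi g$ has Fourier transform $r^{-1}\hat f(\zeta)G_{r\zeta}$, where
\[
G_\zeta(v)=\chi(v)\bigl(e^{i\zeta\cdot v}-\hat\phi(\zeta)(1+i\zeta\cdot v)\bigr),\qquad \hat\phi(\zeta)=\int\phi(v)e^{-i\zeta\cdot v}dv .
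\]
For $|\zeta|\le1$ we have $\hat\phi(\zeta)=1+O(|\zeta|^2)$, so $\|G_\zeta\|_{H^1}\lesssim|\zeta|^2$. For $|\zeta|\ge1$ we have $\|G_\zeta\|_2\lesssim1$ and $\|G_\zeta\|_{H^1}\lesssim|\zeta|$. Hence $\|G_\zeta\|_{H^s}\lesssim\min(|\zeta|^2,|\zeta|^s)$. By Plancherel's theorem,
\[
\int_0^\infty\!\!\int_{\R^k}\alpha^2\,dw\,\frac{dr}r\lesssim\int|\zeta|^2|\hat f(\zeta)|^2d\zeta\int_0^\infty\min(\lambda^2,\lambda^{2s-2})\frac{d\lambda}\lambda\lesssim R^k ,
\]
because $s<1$. This proves \eqref{alpha}.

It remains to prove that $\Theta_F(w,r)\lesssim\alpha(w,r)^2$. By translation and scaling, assume $w=0$ and $r=1$. Write $\alpha=\alpha(0,1)$.

\emph{Step 2: making $M$ isotropic.} Let $M_i$ be the columns of $M$. Then $\partial_if=M_i+\partial_ig$ and $\int\phi\,\partial_ig=0$. Integrating \eqref{iso} against $\phi$ gives
\[
\omega(M_i,M_j)=-\int\phi\,\omega(\partial_ig,\partial_jg)=-\sum_{l=1}^n\int\phi\,(\partial_ig_l\,\partial_jg_{n+l}-\partial_jg_l\,\partial_ig_{n+l}).
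\]
Here $g$ can be replaced by $\chi g$. Since $s\ge\frac12$, Lemma \ref{jac} gives $|\omega(M_i,M_j)|\lesssim\alpha^2$. Apply Lemma \ref{linalg} to $M_1,\dots,M_k$, and let $S$ be $M$ followed by the orthogonal projection onto the resulting subspace $W$. Then $S$ has isotropic image, $\|S\|\le1$, and $\|M-S\|\lesssim\alpha$.

Put $A(v)=m+Sv$ and $e=f-A=g+(M-S)v$. By \eqref{exps} and the Sobolev embedding of $H^s$,
\begin{equation}\label{hor}
\|e\|_{L^{q_1}(B_1)}+\|e\|_{L^\sigma(B_1)}\lesssim\alpha .
\end{equation}

\emph{Step 3: the vertical error.} Let $H(v)=(m,c)\cdot(Sv,0)=(A(v),A_*(v))$, with $c\in\R$ to be chosen. As $S$ has isotropic image, $\partial_iA_*=\frac12\omega(A,\partial_iA)$. We have $H(v)^{-1}F(v)=(e(v),u(v))$, where $u=f_*-A_*-\frac12\omega(A,f)$. By \eqref{contact},
\[
2\partial_iu=\omega(f,\partial_if)-\omega(A,\partial_iA)-\omega(\partial_iA,f)-\omega(A,\partial_if)=\omega(e,\partial_if+\partial_iA).
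\]
Hence $|\nabla u|\le|e|$ a.e. Choose $c$ so that $\int_{B_1}u=0$. The Poincar\'e inequality and \eqref{hor} give $\|u\|_{W^{1,\sigma}(B_1)}\lesssim\alpha$.

On $B_1$ the map $e$ is $2$-Lipschitz and $|e|\le3$. So \eqref{hor} also gives $\||e|^2\|_{W^{1,\sigma}(B_1)}\lesssim\alpha$. By \eqref{exps}, $W^{1,\sigma}(B_1)$ embeds in $L^b(B_1)$. Since $d(F,H)^2\le|e|^2+4|u|$, we obtain
\[
\|d(F,H)\|_{L^{q_2}(B_1)}^2\lesssim\alpha .
\]
With \eqref{hor}, this shows that $\Theta_F(0,1)\lesssim\alpha^2$.
\end{proof}

\section{From maps to sets: Theorem \ref{A}(a) and (b)}

We follow the big pieces scheme of David and Semmes \cite{DS2}; see also \cite{BHHLN,CFZ}. We give a direct proof because our maps are bi-Lipschitz only on a subset, and because one plane must serve for both $\rho_V$ and $\bar\rho_V$.

Let $E$ be $k$-regular. Consider $L\ge1$, a compact set $A\subset\R^k$ and an $L$-Lipschitz map $F:\R^k\to\HH^n$ such that
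\begin{equation}\label{piece}
K:=F(A)\subset E,\qquad d(F(a),F(a'))\ge|a-a'|/L\quad(a,a'\in A).
\end{equation}
Put $\delta(y)=d(y,K)$. Constants in this section may depend on $L$.

\begin{lemma}\label{transfer}
Let $a_0\in A$, $B=B_E(F(a_0),r)$ and $B'=B(a_0,3Lr)$. If $\rho:\HH^n\to[0,\infty)$ is $1$-Lipschitz and $1\le q\le\infty$, then
\[
\|\rho\|_{L^q(B,\mu)}\lesssim\|\delta\|_{L^q(B,\mu)}+\|\rho\circ F\|_{L^q(B')} .
\]
For $q=\infty$ the norms are understood as suprema.
\end{lemma}

\begin{proof}
For $y\in B$ choose $a(y)\in A$ with $d(y,F(a(y)))=\delta(y)\le r$. By \eqref{piece}, $|a(y)-a_0|\le2Lr$. Also $\rho(y)\le\delta(y)+\rho(F(a(y)))$, which settles the case $q=\infty$.

Fix $\lambda>0$. Put $\tau=\min(\lambda,r)$ and $Y=\{y\in B:\rho(y)>3\lambda,\ \delta(y)\le\lambda\}$. For $y\in Y$ we have $\delta(y)\le\tau$ and $\rho(F(a(y)))>2\lambda$. Let $a_1,\dots,a_N$ be a maximal $\tau/L$-separated subset of $\{a(y):y\in Y\}$. The balls $B(F(a_i),2\tau)$ cover $Y$, so $\mu(Y)\lesssim N\tau^k$. The balls $B(a_i,\tau/(3L))$ are disjoint and lie in $B'\cap\{\rho\circ F>\lambda\}$. Therefore
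\[
\mu(B\cap\{\rho>3\lambda\})\le\mu(B\cap\{\delta>\lambda\})+C\,|B'\cap\{\rho\circ F>\lambda\}| .
\]
Integrate against $\lambda^{q-1}d\lambda$.
\end{proof}

\begin{proposition}\label{sets}
Let $E$ be uniformly rectifiable and let $(q_1,q_2)$ be admissible. Then $E$ satisfies $\GL(\Theta_E,1)$, where
\[
\Theta_E(x,r)=\inf_{V\in\cV_k}\Bigl([\bar\rho_V]_{q_1,B_E(x,r)}^2+[\rho_V]_{q_2,B_E(x,r)}^4\Bigr)\le2 .
\]
\end{proposition}

\begin{proof}
We use Christ's dyadic cubes \cite{Ch}, in the form stated in \cite[Section 6.1]{CFZ}. They form nested partitions of $E$. A cube $Q$ of generation $j$ has side $\ell(Q)=2^{-j}$ and diameter at most $D\ell(Q)$, and it contains a ball of $E$ of radius $\ell(Q)/D$. If $E$ is bounded, the first generation has $\diam E\le\ell(Q)\lesssim\diam E$. We regard cubes of different generations as distinct, and $Q\subset Q_0$ means that $Q$ is $Q_0$ or a descendant of $Q_0$. Put
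\[
\Theta(Q)=\sup\{\Theta_E(x,r):x\in Q,\ \ell(Q)/2\le r\le\ell(Q)\}.
\]
A ball $B_E(x_0,R)$ is covered by boundedly many cubes with $R\le\ell(Q_0)<2R$. So it suffices to prove
\begin{equation}\label{goal}
\sum_{Q\subset Q_0}\Theta(Q)\mu(Q)\lesssim\mu(Q_0)\quad\text{for every cube }Q_0 .
\end{equation}

Fix $Q_0$. Apply (R1) in a ball of $E$ contained in $Q_0$. Extend the resulting bi-Lipschitz map to the closure of its domain, and then to $\R^k$ by (R2). This gives $A$ and $F$ as in \eqref{piece}, with $K\subset Q_0$ and $\mu(K)\ge\theta\mu(Q_0)$. The constants $L$ and $\theta>0$ do not depend on $Q_0$. Let $\mathcal G$ be the family of cubes $Q\subset Q_0$ that meet $K$. We first show that
\begin{equation}\label{good}
\sum_{Q\in\mathcal G}\Theta(Q)\mu(Q)\lesssim\mu(Q_0).
\end{equation}

For $Q\in\mathcal G$ choose $a_Q\in A$ with $F(a_Q)\in Q$. Put
\[
r_Q=2D\ell(Q),\qquad B_Q=B_E(F(a_Q),r_Q),\qquad W_Q=B(a_Q,\ell(Q))\times[4Lr_Q,8Lr_Q].
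\]
All balls in the definition of $\Theta(Q)$ lie in $B_Q$. For $(w,r)\in W_Q$ we have $B(w,r)\supset B(a_Q,3Lr_Q)$. Given a horizontal affine map $H$, choose $V\in\cV_k$ containing its image. Then $\bar\rho_V\circ F\le|\bar F-\bar H|$ and $\rho_V\circ F\le d(F,H)$. Applying Lemma \ref{transfer} to $\bar\rho_V$ and $\rho_V$, we get
\begin{equation}\label{split}
\Theta(Q)\lesssim\inf_{W_Q}\Theta_F+[\delta]_{q_1,B_Q}^2+[\delta]_{q_2,B_Q}^4 .
\end{equation}

If $W_Q$ meets $W_{Q'}$, then $\ell(Q)\sim\ell(Q')$ and $d(F(a_Q),F(a_{Q'}))\lesssim\ell(Q)$. By regularity, the sets $W_Q$ thus have bounded overlap. Each has $dw\,dr/r$-measure comparable to $\mu(Q)$. By \eqref{piece}, all of them lie in $B(a_{Q_0},C\ell(Q_0))\times(0,C\ell(Q_0))$. Theorem \ref{maps} now gives $\sum_{Q\in\mathcal G}\mu(Q)\inf_{W_Q}\Theta_F\lesssim\mu(Q_0)$.

Next, $\kappa(\eps)/\eps\to1$ as $\eps\to0$. By admissibility, we can fix $\eps\in(0,1)$ with $2\kappa(\eps)\ge\eps\kappa(q_1)$ and $4\kappa(\eps)\ge\eps\kappa(q_2)$. The center of $B_Q$ lies in $K$, so $[\delta]_{\eps,2B_Q}\le1$. By Lemma \ref{interp}, the last two terms in \eqref{split} are at most $C[\delta]_{\eps,2B_Q}^\eps$. Moreover,
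\[
\sum_{Q\in\mathcal G}\mu(Q)[\delta]_{\eps,2B_Q}^\eps\lesssim\int_{3B_{Q_0}}\ \sum_{Q\in\mathcal G:\ y\in2B_Q}\Bigl(\frac{\delta(y)}{\ell(Q)}\Bigr)^\eps d\mu(y)\lesssim\mu(Q_0).
\]
Indeed, the inner sum has boundedly many terms in each generation, and all of them satisfy $\ell(Q)\gtrsim\delta(y)$. This proves \eqref{good}.

Finally, for $N\in\mathbb N$ let
\[
\Lambda_N=\sup_{Q_0}\frac1{\mu(Q_0)}\sum_{Q\subset Q_0,\ \ell(Q)\ge2^{-N}\ell(Q_0)}\Theta(Q)\mu(Q)\le2(N+1).
\]
The maximal cubes $Q\subset Q_0$ that miss $K$ are disjoint and have total measure at most $(1-\theta)\mu(Q_0)$. So \eqref{good} gives $\Lambda_N\le C+(1-\theta)\Lambda_N$. Thus $\Lambda_N\le C/\theta$ for all $N$, which is \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(a) and (b)]
Let $\nu\in\{2,4\}$, $p'\ge\nu$ and $p'>\kappa(q)$. Then there is $q_0\in[1,q]$ with
\[
\kappa(q_0)<\nu\quad\text{and}\quad p'\kappa(q_0)\ge\nu\kappa(q).
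\]
Indeed, take $q_0=q$ if $\kappa(q)<\nu$, and otherwise take $\kappa(q_0)$ slightly below $\nu$. For $\rho$ as in Lemma \ref{interp}, it follows that $[\rho]_{q,B}^{p'}\lesssim[\rho]_{q_0,2B}^\nu$.

Let $q_2$ be the exponent obtained from $(p',\nu)=(p,4)$. In case (a) let $q_1=1$. In case (b) let $q_1$ be the exponent obtained from $(p',\nu)=(p/2,2)$. The pair $(q_1,q_2)$ is admissible. Using a plane that realizes $\Theta_E(x,2r)$, we get $\beta_q(x,r)^p\lesssim\Theta_E(x,2r)$ in case (a), and $\hb_q(x,r)^p\lesssim\Theta_E(x,2r)$ in case (b). Now apply Proposition \ref{sets}.
\end{proof}

\section{Sharpness: Theorem \ref{A}(c)}

Let $\psi\in C^1(\R^k)$ have a $1$-Lipschitz gradient. Define $\Phi:\R^k\to\HH^n$ by
\[
\xi=(w,0),\qquad\eta=(\nabla\psi(w),0),\qquad t=\tfrac12w\cdot\nabla\psi(w)-\psi(w).
\]
Then $\Phi(w)=(\xi,0,0)\cdot(0,\eta,-\psi(w))$ and $U\circ\Phi=\psi$. By \eqref{vert}, the last coordinate of $\Phi(w)^{-1}\Phi(w')$ equals $\int_0^1(s-\frac12)\frac{d^2}{ds^2}\psi(w+s(w'-w))\,ds$. This is at most $\frac14|w-w'|^2$ in absolute value. Hence
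\[
|w-w'|\le d(\Phi(w),\Phi(w'))\le2|w-w'| ,
\]
and $E=\Phi(\R^k)$ is an intrinsic Lipschitz graph.

\begin{lemma}\label{lower}
For $B=B(w_0,r)\subset\R^k$ and $1\le q\le\infty$,
\[
\beta_q(\Phi(w_0),2r)\gtrsim\inf_{\deg P\le2}\bigl[|\psi-P|^{1/2}\bigr]_{q,B},\qquad
\hb_q(\Phi(w_0),2r)^2\gtrsim\inf_{A\ \mathrm{affine}}[\nabla\psi-A]_{q,B} .
\]
\end{lemma}

\begin{proof}
Fix $V\in\cV_k$. It suffices to bound the two infima by $C[\rho_V\circ\Phi]_{q,B}$ and $C[\bar\rho_V\circ\Phi]_{q,B}$, respectively. Both infima are at most $1$ by Taylor's formula. So we may assume $[\bar\rho_V\circ\Phi]_{1,B}\le c_0$, for a small constant $c_0=c_0(k)$.

Let $W$ be the subspace parallel to $\bar V$. Let $\Pi:\R^{2n}\to\R^k$ be the projection to the first $k$ coordinates, and let $\sigma$ be the least singular value of $\Pi|_W$. There is a unit vector $e\in\R^k$ with $|e\cdot\Pi z|\le\sigma|z|$ for all $z\in W$. Splitting $\bar\Phi(w)-\bar\Phi(w')$ along $W\oplus W^\perp$, we get
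\[
|e\cdot(w-w')|\le4\sigma r+\bar\rho_V(\Phi(w))+\bar\rho_V(\Phi(w'))\qquad(w,w'\in B).
\]
Averaging over $w,w'$ shows that $\sigma\gtrsim1$ if $c_0$ is small.

Thus $V$ has an affine, $\sigma^{-1}$-Lipschitz parametrization $\gamma:\R^k\to V$ with $\Pi\bar\gamma(w)=w$. For all $w,w'$ we have $|w-w'|\le|\bar\Phi(w)-\bar\gamma(w')|\le d(\Phi(w),\gamma(w'))$. The triangle inequality therefore gives
\[
d(\Phi(w),\gamma(w))\le(1+\sigma^{-1})\rho_V(\Phi(w)),\qquad|\bar\Phi(w)-\bar\gamma(w)|\le(1+\sigma^{-1})\bar\rho_V(\Phi(w)).
\]
The second claim follows by taking $A$ to be the first $k$ of the $\eta$-coordinates of $\gamma$.

For the first claim take $P=U\circ\gamma$, a polynomial of degree at most $2$. Apply \eqref{taylor} with $x=\Phi(w)$ and $x'=\gamma(w)$. The first $k$ coordinates of $\xi'-\xi$ vanish, and so do the last $n-k$ coordinates of $\eta$. Hence $\eta\cdot(\xi'-\xi)=0$, and $|\psi-P|\le\frac12d(\Phi,\gamma)^2$.
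\end{proof}

Since $\beta_1\le\beta_q\le\hb_q\lesssim1$, the next two examples prove Theorem \ref{A}(c).

\subsection*{Example 1: $\GL(\beta_1,p)$ fails for all $p<4$}
Let $a_j=j^{-1/2}/\log(j+2)$, and consider the classical Riesz products
\[
R_N(s)=\prod_{j=1}^N\bigl(1+ia_j\cos(4^js)\bigr),\qquad|R_N|\le C_0:=\prod_{j\ge1}(1+a_j^2)^{1/2}<\infty .
\]
The difference $R_j-R_{j-1}$ is bounded by $C_0a_j$, and its frequencies $m$ satisfy $\frac234^j\le|m|\le\frac434^j$. These ranges are disjoint. So $R_N$ converges in $L^2(0,2\pi)$ to a function $R$ with $|R|\le C_0$, $\hat R(0)=1$ and $\hat R(\pm4^j)=ia_j/2$. Let $\psi_0$ be a $2\pi$-periodic function with $\psi_0''=C_0^{-1}\operatorname{Im}R$, and put $\psi(w)=\psi_0(w_1)$.

Fix $j$ and put $h=\pi4^{-j}$. Let $u$ be the third forward difference of $\psi_0$ with step $h$, so that $\hat u(m)=(e^{imh}-1)^3\hat\psi_0(m)$. With norms taken over a period,
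\[
\|u\|_1\gtrsim|\hat u(4^j)|\gtrsim a_jh^2,\qquad
\|u\|_2^2\lesssim\sum_la_l^24^{-4l}\min(1,4^{6(l-j)})\lesssim h^4\sum_la_l^24^{-2|l-j|}\lesssim a_j^2h^4 .
\]
H\"older's inequality $\int|u|\le(\int|u|^{1/2})^{2/3}(\int u^2)^{1/3}$ now gives $\int_0^{2\pi}|u|^{1/2}\gtrsim a_j^{1/2}h$.

Third differences annihilate polynomials of degree at most $2$. So for $4h\le r\le8h$, Lemma \ref{lower} yields
\[
\beta_1(\Phi(w),2r)\gtrsim h^{-1}\fint_{B(w,h)}|u(v_1)|^{1/2}\,dv .
\]
Average over $w\in[0,2\pi]^k$ and use Jensen's inequality. This gives $\int_{[0,2\pi]^k}\beta_1(\Phi(w),2r)^p\,dw\gtrsim a_j^{p/2}$. These ranges of $r$ are disjoint for different $j$, and $\sum_ja_j^{p/2}=\infty$ for $p<4$. Thus $\GL(\beta_1,p)$ fails.

\subsection*{Example 2: $\GL(\beta_q,\kappa(q))$ and $\GL(\hb_q,2\kappa(q))$ fail for all $q$}
Choose integers $N_m\ge1$ with $2^{kN_m}\sim m\log^2(m+1)$. Then
\[
\sum_m2^{-kN_m}<\infty,\qquad\sum_mN_m2^{-kN_m}=\infty .
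\]
Let $\mathcal A_1=\{[0,1)^k\}$. Given $\mathcal A_m$, divide each of its cubes into $2^{kN_m}$ congruent dyadic cubes. Put one of them in $\mathcal S_m$ and the others in $\mathcal A_{m+1}$. The cubes of $\bigcup_m\mathcal S_m$ are disjoint. Those of $\mathcal S_m$ have total volume $2^{-kN_m}\prod_{l<m}(1-2^{-kN_l})\gtrsim2^{-kN_m}$.

Fix a nonzero $\chi\in C_c^\infty((0,1)^k)$ with $\|D^2\chi\|_\infty\le1$. Writing $S=c_S+\ell(S)[0,1)^k$, put
\[
\psi(w)=\sum_m\sum_{S\in\mathcal S_m}\ell(S)^2\chi\bigl((w-c_S)/\ell(S)\bigr).
\]
The supports are disjoint, so $\nabla\psi$ is $1$-Lipschitz. The function $\chi$ is not a polynomial on the unit cube, and finite-dimensional subspaces of $L^{q/2}$ and $L^q$ are closed. By scaling, for all $P$ of degree at most $2$ and all affine $A$,
\[
\bigl\||\psi-P|^{1/2}\bigr\|_{L^q(S)}\gtrsim\ell(S)^{1+k/q},\qquad\|\nabla\psi-A\|_{L^q(S)}\gtrsim\ell(S)^{1+k/q} .
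\]

Let $T$ be one of the first $N_m$ strict dyadic ancestors of $S\in\mathcal S_m$. If $w\in T$ and $\sqrt k\,\ell(T)\le r<2\sqrt k\,\ell(T)$, then $B(w,r)\supset S$. Since $(1+k/q)\kappa(q)=k$, Lemma \ref{lower} gives
\[
\beta_q(\Phi(w),2r)^{\kappa(q)}\gtrsim|S|/|T|,\qquad\hb_q(\Phi(w),2r)^{2\kappa(q)}\gtrsim|S|/|T| .
\]
So this region of pairs $(w,r)$ contributes at least $c|S|$ to each Carleson integral. Each $T$ arises from only one $S$, so the regions are disjoint. The total is at least $c\sum_mN_m2^{-kN_m}=\infty$. \qed

\section{Planes of maximal dimension and Theorem \ref{B}}

\begin{proposition}\label{rigid}
Let $E\subset\HH^n$ be closed, $y\in E$, $r>0$, $\eps\ge0$ and $V,V'\in\cV_n$. Put $\rho=\rho_V+\rho_{V'}$. Assume one of the following.
\begin{enumerate}
\item[(a)] $E$ is $n$-regular, $r\le\diam E$, and $\fint_{B_E(y,r)}\rho\,d\mu\le\eps r$.
\item[(b)] $n=1$, and $\rho\le\eps r$ at three points of $B_E(y,r)$ whose mutual distances are at least $r/10$.
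\end{enumerate}
Then
\[
\bar\rho_V(y)\le\bar\rho_{V'}(y)+C\eps^2r .
\]
\end{proposition}

\begin{proof}
We may assume that $\eps>0$, $r=1$ and $V=\{\eta=0,\ t=0\}$. Then $\bar\rho_V=|\eta|$. Applying \eqref{taylor} with $x\in V$, we see that everywhere in $\HH^n$
\begin{equation}\label{etaU}
|\eta|\le\rho_V,\qquad|U|\le\tfrac12\rho_V^2 .
\end{equation}
We will fix a constant $\eps_0\in(0,\frac1{80})$ below. If $\eps\ge\eps_0$, then $\bar\rho_V(y)\le1+\eps\le C\eps^2$. So assume $\eps<\eps_0$.

Choose $y'\in V'$ with $|\bar y-\bar y'|=\bar\rho_{V'}(y)$. Identify $V'$ with $\R^n$ by an affine isometry that sends $y'$ to $0$. Let $\Delta=B(0,3)\subset V'$, and put
\[
G_0=\{z\in B_E(y,1):\rho(z)\le2\eps\},\qquad G=\{v\in V':d(v,G_0)\le2\eps\}.
\]
Every point of $G_0$ is within $2\eps$ of a point of $G$. For $v\in G$ we have $\rho_V(v)\le4\eps$ and $|\bar v-\bar y'|\le|\bar v-\bar y|\le2$. In particular $G\subset B(0,2)$. We claim that
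\begin{equation}\label{norming}
\sup_\Delta|P|\le\Lambda\sup_G|P|\quad\text{for all polynomials $P$ of degree at most $2$ on }V',
\end{equation}
with $\Lambda\lesssim1$.

In case (b), $G$ contains three points with mutual distances at least $1/20$. Then \eqref{norming} follows from Lagrange interpolation.

In case (a), $\mu(G_0)\gtrsim1$ by Chebyshev's inequality. Take a maximal $\eps_0$-separated subset of $G$. The balls of radius $3\eps_0$ about its points cover $G_0$, so it has at least $c\eps_0^{-n}$ points. Hence the $\eps_0$-neighborhood $Z\subset\Delta$ of $G$ in $V'$ has $|Z|\ge c$, with $c$ independent of $\eps_0$. By equivalence of norms, $\sup_\Delta|\nabla P|\le C\sup_\Delta|P|$. So (R5) gives
\[
\sup_\Delta|P|\le C\sup_Z|P|\le C\sup_G|P|+C\eps_0\sup_\Delta|P| ,
\]
with $C$ independent of $\eps_0$. Choosing $\eps_0$ small proves \eqref{norming}.

On $V'$ the functions $\xi$ and $\eta$ are affine, and $U$ has degree at most $2$. By \eqref{etaU} and \eqref{norming}, on $\Delta$ we have
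\[
|\eta|\le4\Lambda\eps,\qquad|U|\le8\Lambda\eps^2,\qquad\text{and hence}\quad|\nabla U|\lesssim\eps^2 .
\]
If $4\Lambda\eps>1$, the first bound gives $|\eta(y')|\le16\Lambda^2\eps^2$.

Otherwise, let $X$ and $Y$ be the linear parts of $\xi$ and $\eta$ on $V'$. Then $\|Y\|\le1/3$ and $|Xv|^2+|Yv|^2=|v|^2$. Thus $X$ is an $n\times n$ matrix whose singular values are all at least $1/2$. By \eqref{taylor}, $\nabla U=X^{T}\eta$ on $V'$. Because $X$ is square, it follows that $|\eta(y')|\le2|\nabla U(y')|\lesssim\eps^2$.

In both cases $\bar\rho_V(y)\le|\bar y-\bar y'|+|\eta(y')|\le\bar\rho_{V'}(y)+C\eps^2$.
\end{proof}

The assumption $k=n$ is essential here. For $k<n$, the group $\HH^n$ contains an isometric copy of $\R^{k+1}$ in which all $k$-planes are horizontal, and two parallel planes in it violate the conclusion.

\begin{proof}[Proof of Theorem \ref{B}]
By Theorem \ref{A}, (i) implies (ii) and (iv) for every $q$ in the stated ranges.

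Suppose that (ii) holds for one $q$. Then it holds for $q=1$. We have $\beta_{\rm pr}^2\le\hb_1^4$, and Lemma \ref{interp} gives $\beta_\infty(x,r)^{k+1}\lesssim\beta_1(x,2r)\le\hb_1(x,2r)$. So the hypotheses of (R3) hold, and (R3) gives (ii)$\Rightarrow$(iii)$\Rightarrow$(i).

It remains to show that $\GL(\beta_1,4)$ implies $\GL(\hb_1,4)$ when $k=n$. Fix $x\in E$ and $r\le\diam E$, and let $V_{-1}$ realize $\beta_1(x,2r)$. Let $y\in B_E(x,r)$. For $j\ge0$ put $s_j=2^{-j}r$, and let $V_j$ realize $\beta_1(y,s_j)$. The balls defining $V_{j-1}$ and $V_j$ both contain $B(y,s_j)$ and are contained in $B(y,4s_j)$. Hence
\[
\fint_{B_E(y,s_j)}(\rho_{V_{j-1}}+\rho_{V_j})\,d\mu\lesssim s_j\,\beta_1(y,4s_j).
\]
Also $\bar\rho_{V_j}(y)\le2s_j\to0$. Applying Proposition \ref{rigid}(a) at each scale and summing, we get
\[
\bar\rho_{V_{-1}}(y)\lesssim r\sum_{j\ge0}2^{-j}\beta_1(y,4s_j)^2 .
\]
The plane $V_{-1}$ does not depend on $y$. So the Cauchy--Schwarz inequality gives
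\[
\hb_1(x,r)^4\lesssim\beta_1(x,2r)^4+\sum_{j\ge0}2^{-j}\fint_{B_E(x,r)}\beta_1(y,2^{2-j}r)^4\,d\mu(y).
\]
By Fubini's theorem and regularity,
\[
\int_0^R\int_{B_E(x_0,R)}\hb_1^4\,d\mu\,\frac{dr}r\lesssim\int_0^{4R}\int_{B_E(x_0,2R)}\beta_1^4\,d\mu\,\frac{dr}r\lesssim R^n .\qedhere
\]
\end{proof}

\section{The traveling salesman theorem: Theorem \ref{C}}

Here $k=n=1$, and we write $\beta=\beta_\infty$ and $\hb=\hb_\infty$. We repeat the last argument. At scales where Proposition \ref{rigid}(b) does not apply, the set has a gap. As in \cite{Jo,LS2}, we charge those scales to the length of a curve.

First let $E$ be finite, with $D=\diam E>0$. Let $\ell<\infty$ be the infimum of $\cH^1(\Gamma)$ over rectifiable curves $\Gamma\supset E$. Fix such a curve $\Gamma$ with $\cH^1(\Gamma)\le2\ell$. We will prove that for every $\lambda\in(0,1)$,
\begin{equation}\label{absorb}
\widehat{\mathcal T}(E)\le C\lambda^{-2}\mathcal T(E)+C\lambda^2\ell ,
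\end{equation}
where $C$ is absolute.

For $h:E\to[0,\infty)$ put
\[
N_r(h)=r^{-4}\int_{\HH^1}\max_{B_E(x,r)}h\;dx ,
\]
where the maximum over the empty set is $0$. Balls of radius $s$ have volume $cs^4$. For $s\le r$ we therefore have $\max_{B_E(x,r)}h\lesssim s^{-4}\int_{B(x,2r)}\max_{B_E(x',s)}h\,dx'$. Integrating in $x$ gives
\begin{equation}\label{mono}
N_r(h)\lesssim N_s(h)\qquad(0<s\le r).
\end{equation}

\emph{Step 1: counting gaps.} For $y\in E$, let $g_s(y)=0$ if $B_E(y,s)$ contains three points with mutual distances at least $s/10$. Let $g_s(y)=1$ otherwise. We claim that
\begin{equation}\label{gaps}
\int_0^{D/2}N_s(g_s)\,ds\lesssim\ell .
\end{equation}
Put $\Gamma_s=\{z\in\Gamma:s/20\le d(z,E)\le s\}$. Suppose that $s\le D/2$, $y\in B_E(x,s)$ and $g_s(y)=1$. By connectedness, $\Gamma$ has points at distances $s/3$ and $2s/3$ from $y$. If both were within $s/10$ of $E$, we would have $g_s(y)=0$, because $\frac13-\frac15>\frac1{10}$. So one of them, say $z$, satisfies $s/10<d(z,E)\le2s/3$.

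The set $\Gamma\cap B(z,s/20)$ has $\cH^1$-measure at least $s/20$, and it lies in $\Gamma_s\cap B(x,2s)$. Hence
\[
N_s(g_s)\le20s^{-5}\int_{\HH^1}\cH^1(\Gamma_s\cap B(x,2s))\,dx\lesssim\frac{\cH^1(\Gamma_s)}s .
\]
By Fubini's theorem, $\int_0^\infty\cH^1(\Gamma_s)\,ds/s\le(\log20)\,\cH^1(\Gamma)$. This proves \eqref{gaps}.

\emph{Step 2: summing over scales.} Put
\[
h_s(y)=\lambda^{-2}\beta(y,4s)^4+\lambda^2g_s(y).
\]
For $y\in B_E(x,s)$ we have $\beta(y,4s)\lesssim\beta(x,5s)$. Together with \eqref{gaps}, this gives
\begin{equation}\label{hs}
\int_0^{D/2}N_s(h_s)\,ds\lesssim\lambda^{-2}\mathcal T(E)+\lambda^2\ell .
\end{equation}

Fix $x\in\HH^1$, $r\le D/2$ and $y\in B_E(x,r)$. Let $V_{-1}$ realize $\beta(x,2r)$. For $j\ge0$ put $s_j=2^{-j}r$, and let $V_j$ realize $\beta(y,s_j)$. The same inclusions of balls as before give
\[
\rho_{V_{j-1}}+\rho_{V_j}\le8s_j\,\beta(y,4s_j)\quad\text{on }B_E(y,s_j).
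\]
If $g_{s_j}(y)=0$, Proposition \ref{rigid}(b) applies. If $g_{s_j}(y)=1$, we use instead
\[
\bar\rho_{V_{j-1}}(y)\le8s_j\,\beta(y,4s_j)\le4s_j\bigl(\lambda^{-1}\beta(y,4s_j)^2+\lambda\bigr).
\]
In both cases,
\[
\bar\rho_{V_{j-1}}(y)\le\bar\rho_{V_j}(y)+Cs_j\,h_{s_j}(y)^{1/2} .
\]
Since $\bar\rho_{V_j}(y)\le s_j\to0$, we can sum over $j$. The Cauchy--Schwarz inequality then gives $(\bar\rho_{V_{-1}}(y)/r)^2\lesssim\sum_j2^{-3j/2}h_{s_j}(y)$. Therefore
\[
\hb(x,r)^4\lesssim\beta(x,2r)^4+\sum_{j\ge0}2^{-3j/2}\max_{B_E(x,r)}h_{2^{-j}r} .
\]
Integrate, apply \eqref{mono} with $s=2^{-j}r$, and change variables from $r$ to $s$. We obtain
\[
\int_0^{D/2}\int_{\HH^1}\hb(x,r)^4\,dx\,\frac{dr}{r^4}\lesssim\mathcal T(E)+\sum_{j\ge0}2^{-j/2}\int_0^{D/2}N_s(h_s)\,ds .
\]
For $r\ge D/2$ we have $\hb(x,r)^4\lesssim(D/r)^2$, and $\hb(\cdot,r)$ vanishes outside a ball of radius $3r$. So these scales contribute at most $CD$. With \eqref{hs}, this proves \eqref{absorb}.

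\emph{Step 3: conclusion.} By (R4), $\ell\le C\widehat{\mathcal T}(E)$. Since $\ell<\infty$, choosing a small absolute $\lambda$ in \eqref{absorb} gives $\ell\le C\mathcal T(E)$.

Now let $E$ be any set with $\mathcal T(E)<\infty$. Choose finite sets $E_1\subset E_2\subset\dots\subset E$ whose union is dense in $E$. Since $\mathcal T(E_m)\le\mathcal T(E)$, there are curves $\Gamma_m\supset E_m$ with $\cH^1(\Gamma_m)\le C\mathcal T(E)$. As a continuum of finite length, $\Gamma_m$ is the image of a $2\cH^1(\Gamma_m)$-Lipschitz map on $[0,1]$. By the Arzel\`a--Ascoli theorem, a subsequence of these maps converges uniformly. The limit has length at most $2C\mathcal T(E)$. Its image is closed and contains every $E_m$, so it contains $E$. \qed

\begin{thebibliography}{BHHLN}

\bibitem[Az]{Az} J. Azzam, \emph{Bi-Lipschitz parts of quasisymmetric mappings}, Rev. Mat. Iberoam. 32 (2016).

\bibitem[BHHLN]{BHHLN} S. Bortz, J. Hoffman, S. Hofmann, J. L. Luna-Garcia and K. Nystr\"om, \emph{Coronizations and big pieces in metric spaces}, Ann. Inst. Fourier 72 (2022).

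\bibitem[BN]{BN} H. Brezis and H.-M. Nguyen, \emph{The Jacobian determinant revisited}, Invent. Math. 185 (2011), 17--54.

\bibitem[BG]{BG} Yu. A. Brudnyi and M. I. Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Izv. Akad. Nauk SSSR Ser. Mat. 37 (1973), 344--355.

\bibitem[CFZ]{CFZ} Y. Chen, K. F\"assler and K. Zambanini, \emph{On low-dimensional uniform rectifiability in Heisenberg groups -- Part 2}, arXiv:2608.30269.

\bibitem[Ch]{Ch} M. Christ, \emph{A $T(b)$ theorem with remarks on analytic capacity and the Cauchy integral}, Colloq. Math. 60/61 (1990), 601--628.

\bibitem[DS1]{DS1} G. David and S. Semmes, \emph{Singular integrals and rectifiable sets in $\R^n$: Beyond Lipschitz graphs}, Ast\'erisque 193 (1991).

\bibitem[DS2]{DS2} G. David and S. Semmes, \emph{Analysis of and on uniformly rectifiable sets}, Amer. Math. Soc., 1993.

\bibitem[Do]{Do} J. R. Dorronsoro, \emph{A characterization of potential spaces}, Proc. Amer. Math. Soc. 95 (1985), 21--31.

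\bibitem[FPZ]{FPZ} K. F\"assler, A. Pinamonti and K. Zambanini, \emph{On low-dimensional uniform rectifiability in Heisenberg groups}, arXiv:2601.03837.

\bibitem[FV]{FV} K. F\"assler and I. Y. Violo, \emph{On various Carleson-type geometric lemmas and uniform rectifiability in metric spaces: Part 2}, arXiv:2505.15421.

\bibitem[FFP]{FFP} F. Ferrari, B. Franchi and H. Pajot, \emph{The geometric traveling salesman problem in the Heisenberg group}, Rev. Mat. Iberoam. 23 (2007), 437--480.

\bibitem[Ha]{Ha} I. Hahlomaa, \emph{A sufficient condition for having big pieces of bilipschitz images of subsets of euclidean space in Heisenberg groups}, arXiv:1212.0687.

\bibitem[Jo]{Jo} P. W. Jones, \emph{Rectifiable sets and the traveling salesman problem}, Invent. Math. 102 (1990), 1--15.

\bibitem[Ju]{Ju} N. Juillet, \emph{A counterexample for the geometric traveling salesman problem in the Heisenberg group}, Rev. Mat. Iberoam. 26 (2010), 1035--1056.

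\bibitem[Li]{Li} S. Li, \emph{Stratified $\beta$-numbers and traveling salesman in Carnot groups}, J. Lond. Math. Soc. 106 (2022); arXiv:1902.03268.

\bibitem[LS1]{LS1} S. Li and R. Schul, \emph{The traveling salesman problem in the Heisenberg group: upper bounding curvature}, Trans. Amer. Math. Soc. 368 (2016), 4585--4620.

\bibitem[LS2]{LS2} S. Li and R. Schul, \emph{An upper bound for the length of a traveling salesman path in the Heisenberg group}, Rev. Mat. Iberoam. 32 (2016), 391--417.

\bibitem[Sc]{Sc} R. Schul, \emph{Bi-Lipschitz decomposition of Lipschitz functions into a metric space}, Rev. Mat. Iberoam. 25 (2009); arXiv:math/0702630.

\bibitem[WY]{WY} S. Wenger and R. Young, \emph{Lipschitz extensions into jet space Carnot groups}, Math. Res. Lett. 17 (2010), 1137--1149.

\end{thebibliography}

\end{document}
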